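# Promise SAT with arbitrary literals, and an unconditional dichotomy for ordered promise CSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brandts, Wrochna and Živný classified promise SAT when the literals are all the $s$-subsets of a finite domain and the clauses count true literals. We classify it for every finite system of promise literals and every finite system of monotone promise clauses. The boundary is one explicit inequality. We deduce this from a dichotomy for all finite promise CSPs whose polymorphisms are monotone with respect to linear orders. That dichotomy was previously known only on the Boolean domain, and only under the Rich 2-to-1 Conjecture. All our results are unconditional.

## 1. Introduction

### 1.1 Previous results

In $(a,g,k)$-SetSAT, variables range over $[d]$, a literal has the form "$x\in S$" with $|S|=s<d$, and each clause has $k$ literals. We must distinguish formulas in which some assignment satisfies $g$ literals of every clause from those in which no assignment satisfies $a$ literals of every clause. Extending the $(2+\varepsilon)$-SAT theorem [AGH], Brandts, Wrochna and Živný [BWZ] proved that the problem is in P if
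$$\frac{g-a+1}{k-a+1}\ge\frac{s}{s+1},$$
and NP-hard otherwise. The strongest related results I know are these.

* **Other literals.** For an arbitrary family of sets, the non-promise case $a=g=1$ was classified by Chepoi, Creignou, Hermann and Salzer [CCHS].
* **Other clauses.** Brakensiek, Guruswami and Sandeep [BGS] proved a dichotomy for Boolean promise CSPs containing the constraint $x\le y$, *assuming the Rich 2-to-1 Conjecture*. It is still listed as conditional in the recent account [BM], which postdates the proof of the 4-to-1 conjecture [FMW] and an announced proof of the ordinary 2-to-1 conjecture. Unconditional Boolean dichotomies are known for symmetric relations [BG, FKOS] and for linear threshold polymorphisms [BK].
* **Stronger soundness.** Guruswami and Lee [GL] proved that it is hard to colour, with any constant number of colours, a $k$-uniform hypergraph having a nearly balanced $d$-colouring, when $k\ge 2d$ is a multiple of $d$. Much more general results are known under the Rich 2-to-1 Conjecture [BKLM, BBN].

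### 1.2 New results

A *literal system* $\mathcal L$ consists of finite nonempty sets $A,B$ and finitely many pairs $(S_j,T_j)$ with $S_j\subseteq A$ and $T_j\subseteq B$. We require that some map $A\to B$ sends every $S_j$ into $T_j$. A literal $(x,j)$ is *strongly true* under an $A$-valued assignment if $x\in S_j$. It is *weakly true* under a $B$-valued assignment if $x\in T_j$.

A *clause system* $\mathcal C$ is a finite nonempty set of pairs $(P,Q)$ of upward-closed sets $\emptyset\ne P\subseteq Q\subsetneq\{0,1\}^k$, where $k$ may depend on the pair. A clause consists of such a pair and any $k$ literals. It is strongly satisfied if its vector of strong truth values lies in $P$, and weakly satisfied if its vector of weak truth values lies in $Q$.

The problem $\mathrm{SAT}(\mathcal L,\mathcal C)$ is to distinguish strongly satisfiable formulas from those that are not weakly satisfiable.

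Call a set $F$ of indices *contradictory* if $\bigcap_{j\in F}T_j=\emptyset$. Call $I\subseteq[k]$ *blocking* for $(P,Q)$ if every $z\in Q$ has a 1 in $I$. Write $\Delta(X)$ for the set of probability distributions on $X$, and put
$$\sigma(\mathcal L)=\max_{F\text{ contradictory}}\ \max_{\mu\in\Delta(A)}\ \min_{j\in F}\mu(S_j),$$
$$\rho(\mathcal C)=\min_{(P,Q)\in\mathcal C}\ \min_{I\text{ blocking}}\ \min_{\nu\in\Delta(P)}\ \max_{i\in I}\nu(z_i=1).$$
Set $\sigma=0$ if no set is contradictory. Both numbers are rational and computable by linear programming.

**Theorem 1.** If $\sigma(\mathcal L)\le\rho(\mathcal C)$, then a weakly satisfying assignment of a strongly satisfiable formula can be found in deterministic polynomial time. Otherwise $\mathrm{SAT}(\mathcal L,\mathcal C)$ is NP-hard.

**Corollary 2.** Let the clauses be "at least $g$ of $k$" versus "at least $a$ of $k$", where $1\le a\le g\le k$. Then $\rho=\frac{g-a+1}{k-a+1}$. Moreover:

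1. Suppose $A=B$, $S_j=T_j$ for all $j$, and $\bigcap_jS_j=\emptyset$. Then $\sigma=1-1/h$, where $h$ is the Helly number: the largest size of an inclusion-minimal subfamily with empty intersection.
2. Suppose the strong literals are the $s$-subsets of $[d]$. Let a weak assignment give each variable a list of $b\le d-s$ values, with a literal weakly true if its set meets the list. Then $\sigma=s/(s+b)$.

The main theorem of [BWZ] is the case $b=1$ of part 2.

Theorem 1 follows from a more general dichotomy. A *template* is a pair of similar finite relational structures $\mathbf A\to\mathbf B$. The problem $\mathrm{PCSP}(\mathbf A,\mathbf B)$ is to distinguish instances that map homomorphically to $\mathbf A$ from those that do not map to $\mathbf B$. A *polymorphism* is a homomorphism $f:\mathbf A^X\to\mathbf B$ with $X$ finite and nonempty. For $\pi:X\to Y$, the *minor* $z\mapsto f(z\circ\pi)$ is again a polymorphism.

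Call the template *ordered* if there are linear orders on $A$ and $B$ for which every polymorphism is monotone. This holds whenever one pair of relations consists of a linear order on $A$ and a partial order on $B$: take a linear extension of the latter.

Let $\lambda$ be the following probability measure on $\Delta(A)$: choose a nonempty $D\subseteq A$ uniformly, then choose $\mu$ uniformly from the simplex $\Delta(D)$. Define
$$\operatorname{dis}_f(\mu)=\Pr_{x,y\sim\mu^X}[f(x)\ne f(y)],\qquad \operatorname{dis}(f)=\mathbb E_{\mu\sim\lambda}\operatorname{dis}_f(\mu),$$
where $x,y$ are independent. The template is *sharp* if the infimum of $\operatorname{dis}(f)$ over its polymorphisms is $0$.

**Theorem 3.** Let $(\mathbf A,\mathbf B)$ be an ordered template on arbitrary finite domains. If it is sharp, the decision problem $\mathrm{PCSP}(\mathbf A,\mathbf B)$ is in P. Otherwise it is NP-hard.

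**Corollary 4.** An ordered Boolean PCSP is in P if it has symmetric polymorphisms of infinitely many arities, and is NP-hard otherwise.

This removes the conjecture from the dichotomy of [BGS]. The same method strengthens the hardness half of [BWZ] in another direction.

**Theorem 5.** Fix $k,d,r\ge2$ with $(k,d)\ne(2,2)$. Given a $k$-uniform hypergraph, it is NP-hard to distinguish the following cases.

* There is a $d$-colouring in which every colour occurs between $\lceil k/d\rceil-1$ and $\lfloor k/d\rfloor+1$ times in every edge.
* Every $r$-colouring has a monochromatic edge.

To see the connection, let $d=s+1$. Then $g/k<s/(s+1)$ is equivalent to $k-g\ge\lfloor k/d\rfloor+1$. In the first case, the clauses $\bigvee_{y\in e}(y\ne i)$, for edges $e$ and $i\in[d]$, are therefore $g$-satisfiable. So throughout the hard range of $(1,g,k)$-SetSAT, hardness holds for colouring formulas, even if the algorithm may use any constant number of colours.

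Theorem 5 also covers $(k-1)$-rainbow colourable hypergraphs ($d=k-1$) and hypergraphs of discrepancy one ($d=2$, $k$ odd).

### 1.3 Method and credit

The core of the paper is a Label Cover decoding theorem for Lipschitz functions on tori (Section 3).

I recall three of its ingredients and applications from an OpenAI manuscript on three-colourable graphs [OAI]: adding scaled random phases from several Label Cover layers, decoding them with Austin's junta theorem [Aus], and using distances to colour classes in a glued metric. I cite that manuscript from memory and use no result from it. I claim no priority for the graph case $k=2$ of Section 6.

To my knowledge, the use of Lebesgue's covering theorem to align the layers is new, as is the smoothing of monotone polymorphisms in Section 4. The principle that cyclic symmetry and monotonicity force a sharp threshold is due to Friedgut and Kalai [FK]. It was brought to PCSPs by Barto (see [BM]) and developed in [BGS].

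## 2. Tools

Let $\mathbb T=\mathbb R/\mathbb Z$. We write $\|\cdot\|$ for the sup norm on $\mathbb R^X$ and the sup metric on $\mathbb T^X$. Lipschitz constants refer to these. For $\tau\in\mathbb T$, the point $x+\tau$ is obtained by adding $\tau$ to every coordinate of $x$. Random points are uniform unless stated otherwise.

A *Label Cover* instance consists of a bipartite multigraph $(U,V,E)$, alphabets $\Sigma_U,\Sigma_V$, and maps $\pi_e:\Sigma_U\to\Sigma_V$ for $e\in E$. A labelling $\ell$ satisfies $e=(u,v)$ if $\pi_e(\ell(u))=\ell(v)$. The *value* is the largest fraction of edges that one labelling satisfies.

We use three classical results.

* **Label Cover** [PCP]. For every $\zeta>0$ there are alphabets for which it is NP-hard to distinguish value $1$ from value less than $\zeta$.
* **Friedgut's theorem** [Fri]. For $f:\{0,1\}^n\to\{0,1\}$, let $\operatorname{Inf}(f)=\sum_i\Pr[f(x)\ne f(x\oplus e_i)]$. If $\operatorname{Inf}(f)\le C$, then $f$ agrees, outside a set of measure $\varepsilon$, with a function of a number of coordinates bounded in terms of $C$ and $\varepsilon$ only.
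* **Lebesgue's covering theorem** [HW]. If finitely many closed sets cover $[0,1]^m$ and none meets two opposite facets, then some point lies in $m+1$ of them.

Let $G:[0,1]^X\to[0,1]^W$ be measurable. Call $J\subseteq X$ an *$\varepsilon$-junta set* for $G$ if $\mathbb E\|G-\tilde G\|\le\varepsilon$ for some $\tilde G$ depending only on the coordinates in $J$. In that case
$$\mathbb E\|G(x)-G(x')\|\le2\varepsilon\quad\text{whenever $x,x'$ are each uniform and agree on }J.\tag{1}$$

The *influence* $\iota_c(G)$ is $\mathbb E\|G(x)-G(x')\|$, where $x'$ is $x$ with coordinate $c$ resampled. For independent $x,x'$ we have $\mathbb E\|G(x)-G(x')\|\le2\varepsilon+\sum_{c\in J}\iota_c(G)$: resample the coordinates outside $J$ together, then those in $J$ one at a time. Passing through an independent third point gives
$$\mathbb E\|G(x)-G(x')\|\le4\varepsilon+2\sum_{c\in J}\iota_c(G)\quad\text{for every coupling of uniform }x,x'.\tag{2}$$
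We apply these notions to functions on $\mathbb T^X$ through the map $[0,1]\to\mathbb T$.

Suppose $F:[0,1]^X\to[0,1]$ is either Lipschitz, or Borel and monotone in one direction or the other on each axis-parallel line. Let $I_c(F)$ be the expected total variation of $F$ on a random line in direction $c$. Clearly $\iota_c(F)\le I_c(F)$.

**Lemma 6.**

(a) For all $C,\varepsilon>0$ there is $K'(C,\varepsilon)\ge1$ such that every such $F$ with $\sum_cI_c(F)\le C$ has an $\varepsilon$-junta set of size at most $K'(C,\varepsilon)$.

(b) (Cf. [Aus].) Every $L$-Lipschitz $G:[0,1]^X\to[0,1]^W$ satisfies $\sum_c\iota_c(G)\le WL$. It has an $\varepsilon$-junta set of size at most $K(W,L,\varepsilon):=W K'(L,\varepsilon/W)$.

*Proof.* (a) Choose an integer $b\ge1$ with $2^{-b}C\le\varepsilon/3$. Let $\bar F$ be the conditional expectation of $F$ given the first $b$ binary digits of every coordinate.

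On any line, the oscillations of $F$ over the $2^b$ dyadic intervals sum to at most its total variation. Resampling the later digits of coordinate $c$ thus changes $F$ by at most $2^{-b}I_c(F)$ in expectation. Doing this for all coordinates in turn gives $\mathbb E|F-\bar F|\le\varepsilon/3$.

Regard $\bar F$ as a function of $b|X|$ bits. Flipping one digit of coordinate $c$ changes it by at most $I_c(F)$ in expectation. Hence
$$\int_0^1\operatorname{Inf}(\mathbf 1[\bar F>y])\,dy\le bC.$$
Let $n=\lceil3/\varepsilon\rceil$. For each $j\in[n]$ choose $y_j\in[\frac{j-1}n,\frac jn)$ with $\operatorname{Inf}(\mathbf 1[\bar F>y_j])\le nbC$. The average of these $n$ indicators is pointwise within $1/n$ of $\bar F$. Apply Friedgut's theorem to each with error $\varepsilon/3$, and take all the coordinates whose digits are used.

(b) Each component $F$ of $G$ is differentiable almost everywhere, with $\sum_c|\partial_cF|\le L$. Hence $\sum_cI_c(F)=\mathbb E\sum_c|\partial_cF|\le L$. Summing over the components gives the first claim. Applying (a) to each component gives the second. ∎

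## 3. Decoding Lipschitz functions on tori

Fix a Label Cover instance and an integer $m$. A *question* is a tuple $q\in(U\cup V)^m$. Its label set $\Sigma_q$ is the product of the alphabets of its entries.

An *arrow* $q\xrightarrow{\pi}q'$ replaces one entry $u$ of $q$ by $v$, along an edge $e=(u,v)$. The map $\pi:\Sigma_q\to\Sigma_{q'}$ applies $\pi_e$ in that position and is the identity elsewhere.

**Theorem 7.** For every integer $W\ge1$ and reals $L\ge1$ and $0<\delta\le1$, there are $m\in\mathbb N$ and $\varepsilon,\zeta>0$ with the following property. Suppose a Label Cover instance, over any alphabets, admits maps $G_q:\mathbb T^{\Sigma_q}\to[0,1]^W$, one for each question, such that:

* **(G1)** every $G_q$ is $L$-Lipschitz;
* **(G2)** $\|G_{q'}(y)-G_q(y\circ\pi)\|\le\varepsilon$ for every arrow $q\xrightarrow{\pi}q'$ and every $y$;
* **(G3)** for all $q$ and $x$ there is $\tau\in\mathbb T$ with $\|G_q(x+\tau)-G_q(x)\|\ge\delta$.

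Then the instance has value at least $\zeta$.

The proof builds random inputs indexed by $t\in[0,1]^m$. On the facet $t_h=1$ the resulting function depends on the $h$-th edge only through one endpoint, and on the facet $t_h=0$ essentially only through the other. Every $t$ has an influential label, and the number of influential labels is bounded independently of $m$. Lebesgue's theorem then gives one label that is influential on two opposite facets.

*Proof.* Define, in this order,
$$\varepsilon_0=\frac{\delta^2}{16L},\qquad \gamma=\frac{\varepsilon_0}{K(W,L,\varepsilon_0)},\qquad m=\Big\lceil\frac{2WL}\gamma\Big\rceil,\qquad N=\Big\lceil\frac{2^{m+3}mL}\gamma\Big\rceil,$$
$$\Lambda=\{0,\tfrac1N,\dots,1\}^m,\qquad \varepsilon=\frac{\gamma}{32m|\Lambda|},\qquad K=K(W,2^mL,\varepsilon),\qquad \zeta=\frac1{mK^2|\Lambda|^2}.$$
None of these depends on the alphabets.

**Step 1: random inputs.** For $S\subseteq[m]$, let $\Sigma_S$ be the $m$-fold product with factor $\Sigma_U$ in the positions of $S$ and $\Sigma_V$ elsewhere. Put
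$$\Omega=\{(S,b):S\subseteq[m],\ b\in\Sigma_S\}.$$
For $t\in[0,1]^m$ define
$$\alpha_S(t)=\prod_{h\in S}\min(1,2t_h)\prod_{h\notin S}\min(1,2-2t_h).$$
These weights lie in $[0,1]$ and are $2m$-Lipschitz. Moreover:

* $\alpha_{S(t)}(t)=1$ for $S(t)=\{h:t_h\ge1/2\}$;
* if $t_h=1$, only sets containing $h$ have nonzero weight;
* if $t_h=0$, only sets avoiding $h$ have nonzero weight.

Fix $\mathbf e=(e_1,\dots,e_m)\in E^m$ with $e_h=(u_h,v_h)$, and let $q=(u_1,\dots,u_m)$. Let $p_S:\Sigma_{[m]}\to\Sigma_S$ apply $\pi_{e_j}$ in each position $j\notin S$. Let $r_S:\Sigma_S\to\Sigma_\emptyset$ apply $\pi_{e_j}$ in each position $j\in S$. Thus $r_S\circ p_S=p_\emptyset$.

For $\theta\in[0,1]^\Omega$, define $X_{t,\theta}\in\mathbb T^{\Sigma_q}$ and $\Psi_t(\theta)$ by
$$X_{t,\theta}(a)=\sum_S\alpha_S(t)\,\theta(S,p_S(a))\bmod1,\qquad \Psi_t(\theta)=G_q(X_{t,\theta}).$$

**Step 2: local lists.** A *facet pair* is a pair $(h,t)$ with $t\in\Lambda$ and $t_h\in\{0,1\}$. There are at most $m|\Lambda|$ of them. Write $\mathbf e_{-h}=(e_j)_{j\ne h}$. For each facet pair we define a function $\Phi_{h,t}$.

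* If $t_h=1$, put $\Phi_{h,t}=\Psi_t$. It is a function of the coordinates $(S,b)$ with $h\in S$. For these $S$, the map $p_S$ does not involve $e_h$. So $\Phi_{h,t}$ is determined by $h$, $t$, $\mathbf e_{-h}$ and $u_h$.
* If $t_h=0$, let $q\xrightarrow{\pi}q'$ be the arrow along $e_h$ in position $h$. For $h\notin S$ we have $p_S=p'_S\circ\pi$, where $p'_S$ applies $\pi_{e_j}$ in the positions $j\notin S\cup\{h\}$. Hence $X_{t,\theta}=X'_{t,\theta}\circ\pi$, where
$$X'_{t,\theta}(a')=\sum_{S\not\ni h}\alpha_S(t)\,\theta(S,p'_S(a'))\bmod 1.$$
Put $\Phi_{h,t}(\theta)=G_{q'}(X'_{t,\theta})$. It is a function of the coordinates $(S,b)$ with $h\notin S$. It is determined by $h$, $t$, $\mathbf e_{-h}$ and $v_h$.

In both cases $\Phi_{h,t}$ is $2^mL$-Lipschitz. By Lemma 6(b) it has an $\varepsilon$-junta set $J_{h,t}$ of size at most $K$ among the coordinates just specified. Choose this set by a fixed rule depending only on $h$, $t$ and the function $\Phi_{h,t}$.

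By (G2), $\|\Phi_{h,t}-\Psi_t\|\le\varepsilon$ everywhere. So $J_{h,t}$ is a $2\varepsilon$-junta set for $\Psi_t$.

Define
$$\mathsf U_h=\{b_h:(S,b)\in J_{h,t},\ t\in\Lambda,\ t_h=1\}\subseteq\Sigma_U,$$
$$\mathsf V_h=\{b_h:(S,b)\in J_{h,t},\ t\in\Lambda,\ t_h=0\}\subseteq\Sigma_V.$$
Each list has size at most $K|\Lambda|$. Given $h$ and $\mathbf e_{-h}$, the first depends only on $u_h$, and the second only on $v_h$. In Steps 3–5 we prove:
$$\text{for every }\mathbf e\text{ there is }h\text{ with }\pi_{e_h}(\mathsf U_h)\cap\mathsf V_h\ne\emptyset.\tag{3}$$

**Step 3: influential labels exist and are few.** For $\eta\in\mathbb T^{\Sigma_\emptyset}$ put
$$H_{t,\theta}(\eta)=G_q(X_{t,\theta}+\eta\circ p_\emptyset).$$
This function is $L$-Lipschitz, with no dependence on $m$. We claim that, for all $t$ and $\theta$,
$$\sum_c\iota_c(H_{t,\theta})\le WL\qquad\text{and}\qquad\max_c\iota_c(H_{t,\theta})\ge\gamma.\tag{4}$$

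The first bound is Lemma 6(b). For the second, write $H=H_{t,\theta}$. By (G3), for every $\eta$ some $\tau$ gives $\|H(\eta+\tau)-H(\eta)\|\ge\delta$. By (G1), this quantity is at least $\delta/2$ on an arc of values of $\tau$ of length $\delta/L$. Hence
$$\mathbb E_{\eta,\tau}\|H(\eta+\tau)-H(\eta)\|\ge\frac{\delta^2}{2L}=8\varepsilon_0.$$
Let $J$ be an $\varepsilon_0$-junta set for $H$ of size at most $K(W,L,\varepsilon_0)$. By (2), $\sum_{c\in J}\iota_c(H)\ge2\varepsilon_0$. This proves (4).

Also, if $\|t-t'\|\le1/N$, then $\|X_{t,\theta}-X_{t',\theta}\|\le2^{m+1}m/N$. Therefore, for every $c$,
$$|\iota_c(H_{t,\theta})-\iota_c(H_{t',\theta})|\le2^{m+2}mL/N\le\gamma/2.\tag{5}$$

**Step 4: influential labels are recorded by the lists.** Fix a facet pair $(h,t)$, and put
$$R_{h,t}=\{r_S(b):(S,b)\in J_{h,t}\}\subseteq\Sigma_\emptyset.$$
Let $\eta'$ be uniform among the points of $\mathbb T^{\Sigma_\emptyset}$ that vanish on $R_{h,t}$. With $\eta$ uniform and independent of $\eta'$, define
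$$Z_{h,t}(\theta)=\mathbb E_{\eta,\eta'}\|H_{t,\theta}(\eta)-H_{t,\theta}(\eta+\eta')\|.$$

Let $\theta\oplus\eta$ be obtained from $\theta$ by adding $\eta(r_{S(t)}(b))$, modulo 1, to each coordinate $(S(t),b)$. For fixed $\eta$, this operation preserves the uniform measure. Since $\alpha_{S(t)}(t)=1$,
$$H_{t,\theta}(\eta)=\Psi_t(\theta\oplus\eta).$$
The points $\theta\oplus\eta$ and $\theta\oplus(\eta+\eta')$ agree on $J_{h,t}$. So (1) gives $\mathbb E_\theta Z_{h,t}(\theta)\le4\varepsilon$.

Now let $c\notin R_{h,t}$, and let $\tilde\eta$ be $\eta$ with coordinate $c$ resampled. The pairs $(\eta,\eta+\eta')$ and $(\tilde\eta,\eta+\eta')$ have the same law. By the triangle inequality,
$$\iota_c(H_{t,\theta})\le2Z_{h,t}(\theta).$$

Summing over all facet pairs gives $\mathbb E_\theta\sum2Z_{h,t}(\theta)\le8\varepsilon m|\Lambda|=\gamma/4$. We can therefore fix a single $\theta$ such that, for every facet pair and every $c$,
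$$\iota_c(H_{t,\theta})\ge\gamma\ \Longrightarrow\ c\in R_{h,t}.\tag{6}$$
This $\theta$ depends on $\mathbf e$, but the lists do not depend on $\theta$.

**Step 5: the covering argument.** Using (4), colour each $t\in\Lambda$ with some $c(t)\in\Sigma_\emptyset$ such that $\iota_{c(t)}(H_{t,\theta})\ge\gamma$. Let $C_c$ be the set of points of $[0,1]^m$ at distance at most $1/(2N)$ from a grid point of colour $c$. These closed sets cover the cube.

No point lies in $m+1$ of them. Otherwise there would be $m+1$ grid points with distinct colours at pairwise distance at most $1/N$. By (5), all these colours would have influence at least $\gamma/2$ at one of those grid points. Since $(m+1)\gamma/2>WL$, this contradicts (4).

By Lebesgue's theorem, some $C_c$ meets two opposite facets. So there are $h$ and grid points $t,t'$ of colour $c$ with $t_h=1$ and $t'_h=0$. By (6), $c\in R_{h,t}\cap R_{h,t'}$. The first membership gives $c_h\in\pi_{e_h}(\mathsf U_h)$, and the second gives $c_h\in\mathsf V_h$. This proves (3).

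**Step 6: decoding.** By (3) and averaging, we can fix $h$ and $\mathbf e_{-h}$ so that $\pi_{e_h}(\mathsf U_h)\cap\mathsf V_h\neq\emptyset$ for at least a $1/m$ fraction of the edges $e_h$. By Step 2, each non-isolated vertex now has its own list, of size at most $K|\Lambda|$.

Label each vertex independently and uniformly from its list, or arbitrarily if it has no nonempty list. The expected fraction of satisfied edges is at least $1/(mK^2|\Lambda|^2)=\zeta$. ∎

## 4. The ordered dichotomy

### 4.1 Sharp templates are tractable

The basic linear program of an instance has a distribution $\mu_v\in\Delta(A)$ for each variable $v$. For each constraint $R(v_1,\dots,v_r)$ it has a distribution on $R^{\mathbf A}$ with marginals $\mu_{v_1},\dots,\mu_{v_r}$.

We use its singleton version (see [CZ]). Start with lists $D_v=A$. Delete $a$ from $D_v$ if no LP solution has $\mu_v(a)=1$ and every $\mu_u$ supported on $D_u$. Repeat until nothing changes, and accept if no list is empty.

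This takes polynomial time. The values of a homomorphism to $\mathbf A$ are never deleted, so yes-instances are accepted.

Conversely, suppose the algorithm accepts. For each $v$ and $a\in D_v$, take a witnessing LP solution. Form a convex combination of all these solutions, with coefficients uniform on the simplex.

The resulting $\mu_v$ is the image of the coefficient vector under an affine map *onto* $\Delta(D_v)$. Its law is therefore absolutely continuous with respect to the uniform measure on $\Delta(D_v)$, and hence with respect to $\lambda$.

Take polymorphisms $f_j$ with $\operatorname{dis}(f_j)\to0$. Then $\operatorname{dis}_{f_j}\to0$ in $\lambda$-probability. By absolute continuity, $\operatorname{dis}_{f_j}(\mu_v)\to0$ in probability for each $v$. So there are an LP solution and a polymorphism $f:A^X\to B$ with $\operatorname{dis}_f(\mu_v)<1/r$ for all $v$, where $r$ is the largest arity of a relation.

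Let $h(v)$ be the most likely value of $f$ under $\mu_v^X$. Its probability is at least $1-\operatorname{dis}_f(\mu_v)>1-1/r$.

For any constraint, draw $|X|$ independent tuples from its LP distribution and apply $f$. The result always lies in $R^{\mathbf B}$. By the union bound, it equals the tuple of $h$-values with positive probability. Thus $h$ is a homomorphism to $\mathbf B$.

### 4.2 Smoothing monotone polymorphisms

Now let the template be ordered, and suppose that $\operatorname{dis}(f)\ge\omega>0$ for every polymorphism $f$. Identify $B$, in order, with $\{0,1/|B|,\dots,(|B|-1)/|B|\}$. Put
$$\beta=\frac{\omega}{8|A|^2},\qquad \varepsilon_1=\frac{\omega}{12|B|},\qquad K_1=K'(3/\beta^2,\varepsilon_1),\qquad M=\Big\lceil\frac{6K_1}{\beta^2\varepsilon_1}\Big\rceil.$$

For $\xi\in[0,1]^{\mathbb Z_M}$, cut the circle at the points $c_i=(i+\xi_i/2)/M$. Consecutive cuts are at least $1/(2M)$ apart. For $w\in A^{\mathbb Z_M}$, let $w_\xi:\mathbb T\to A$ take the value $w_i$ on the arc $[c_i,c_{i+1})$.

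For a polymorphism $f:A^X\to B$, define a map $G_f$ on $\mathbb T^X$, with one component for each $w\in A^{\mathbb Z_M}$, by
$$G_f(x)_w=\mathbb E_\xi\, f(w_\xi\circ x).$$
If $f'$ is the minor of $f$ under $\pi$, then $G_{f'}(y)=G_f(y\circ\pi)$.

**Lemma 8.** $G_f$ is $2M^2$-Lipschitz.

*Proof.* By subdividing a shortest path, it suffices to treat points $x,x'$ at distance $r\le1/(4M)$. Fix $w$. Move each cut by $r$ so that the larger of its two adjacent values gains ground:
$$c_i'=\begin{cases}c_i+r&\text{if }w_{i-1}>w_i,\\ c_i-r&\text{otherwise.}\end{cases}$$
This replaces $\xi$ by a translate $\xi'$ with $\xi'_i=\xi_i\pm2Mr$, where the signs depend only on $w$. The probability that $\xi'$ leaves the cube is at most $2M^2r$.

Suppose $\xi'$ is in the cube. We claim that $w_\xi(y')\le w_{\xi'}(y)$ whenever $y$ is within $r$ of $y'$. Let $y'\in[c_i,c_{i+1})$, so that $y\in[c_i-r,c_{i+1}+r)$. Then $y$ lies in the new arc numbered $i-1$, $i$ or $i+1$.

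* In arc $i-1$, we must have $c_i'=c_i+r$, so $w_{i-1}>w_i$.
* In arc $i$, the two values are equal.
* In arc $i+1$, we must have $c'_{i+1}=c_{i+1}-r$, so $w_{i+1}\ge w_i$.

This proves the claim. By monotonicity, $f(w_\xi\circ x')\le f(w_{\xi'}\circ x)$. Translation preserves measure, so integrating gives $G_f(x')_w\le G_f(x)_w+2M^2r$. Exchange $x$ and $x'$ to finish. ∎

**Lemma 9.** For all $f$ and $x$ there is $\tau$ with $\|G_f(x+\tau)-G_f(x)\|\ge1/M$.

*Proof.* Suppose this fails for some $f$ and $x$. For each $\xi$, the function $g_\xi(w)=f(w_\xi\circ x)$ is a minor of $f$, so $\operatorname{dis}(g_\xi)\ge\omega$. We will show that $\mathbb E_\xi\operatorname{dis}(g_\xi)<\omega$.

Let $\bar g(w)=\mathbb E_\xi g_\xi(w)=G_f(x)_w$. The law of $\xi$ is invariant under cyclic shifts, so $G_f(x+j/M)_w=\bar g((w_{i+j})_i)$. Thus a cyclic shift of $w$ changes $\bar g(w)$ by at most $1/M$.

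Let $\mu\in\Delta(A)$ have support $D$, with least element $\bot$ and greatest element $\top$. Define
$$d_i(\mu)=\mathbb E_{w\sim\mu^M}\big[\bar g(w^{i\to\top})-\bar g(w^{i\to\bot})\big],\qquad d(\mu)=\sum_id_i(\mu).$$
Here $w^{i\to a}$ is $w$ with entry $i$ replaced by $a$. The integrand is nonnegative. Approximate cyclic invariance gives $|d_i-d_j|\le2/M$, and so
$$d_i(\mu)\le\frac{d(\mu)+2}{M}.\tag{7}$$

*Most $\mu$ have bounded $d(\mu)$.* Under $\lambda$, condition on $D$ and let $n=|D|$. If $n=1$, then $d(\mu)=0$. Otherwise use the coordinates $(\mu(a))_{a\in D\setminus\{\bot\}}$, in which the density is $(n-1)!$.

By the product rule, $d(\mu)$ is the partial derivative of $\mathbb E_{\mu^M}\bar g\in[0,1]$ with respect to $\mu(\top)$. Its integral along that coordinate is at most 1. The other coordinates range over a set of volume $1/(n-2)!$. Hence the conditional mean of $d(\mu)$ is at most $n-1\le|A|$.

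Call $\mu$ *good* if $d(\mu)\le1/\beta$ and $\mu(a)\ge\beta$ for every $a\in D$. When $n\ge2$, each $\mu(a)$ has density at most $n-1$. Together with Markov's inequality, this gives
$$\lambda(\mu\text{ is not good})\le|A|\beta+|A|^2\beta\le\omega/4.$$

*For good $\mu$, the value of $g_\xi$ is concentrated.* Fix a good $\mu$. Let $\psi:[0,1]\to D$ be a nondecreasing map that sends Lebesgue measure to $\mu$. Define a function of $2M$ variables by
$$F(\xi,u)=g_\xi(w),\qquad w_i=\psi(u_i).$$
It is monotone in $u_i$, and $I_{u_i}(F)=d_i(\mu)$.

Increasing $\xi_i$ only changes some inputs of $f$ from $w_i$ to $w_{i-1}$. So $F$ is monotone on every line in direction $\xi_i$. On such a line it lies between the values obtained by setting $(w_{i-1},w_i)$ to $(\bot,\bot)$ and to $(\top,\top)$. Neither of these bounds depends on $\xi_i$.

Split the difference of these bounds at $(\top,\bot)$. After averaging over $\xi$, one part is the integrand of $d_i$ conditioned on $w_{i-1}=\top$. The other is the integrand of $d_{i-1}$ conditioned on $w_i=\bot$. Both conditioning events have probability at least $\beta$. Therefore
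$$I_{\xi_i}(F)\le\frac{d_{i-1}(\mu)+d_i(\mu)}\beta.$$

The $2M$ variations of $F$ thus sum to at most $3/\beta^2$. By (7), each is at most $6/(\beta^2M)\le\varepsilon_1/K_1$. Lemma 6(a) and (2) give
$$\mathbb E_{\xi,u,u'}|F(\xi,u)-F(\xi,u')|\le6\varepsilon_1.$$
Distinct elements of $B$ differ by at least $1/|B|$. So $\mathbb E_\xi\operatorname{dis}_{g_\xi}(\mu)\le6\varepsilon_1|B|=\omega/2$.

Averaging over $\mu$ gives $\mathbb E_\xi\operatorname{dis}(g_\xi)\le\omega/2+\omega/4<\omega$, a contradiction. ∎

### 4.3 Proof of Theorem 3

It remains to prove hardness in the setting of Section 4.2. Take $m$ and $\zeta$ from Theorem 7 with $W=|A|^M$, $L=2M^2$ and $\delta=1/M$. We reduce from Label Cover with soundness $\zeta$, using the standard long-code construction [BBKO].

The variables are the pairs $(q,z)$, where $q$ is a question and $z\in A^{\Sigma_q}$. On the variables of each $q$, impose the relations of $\mathbf A^{\Sigma_q}$. For every arrow $q\xrightarrow{\pi}q'$, identify $(q',z)$ with $(q,z\circ\pi)$. Since $m$ and the alphabets are fixed, this takes polynomial time.

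If a labelling $\ell$ satisfies every edge, then $(q,z)\mapsto z(\ell(q))$ is a homomorphism to $\mathbf A$. Here $\ell(q)$ is the tuple of labels of the entries of $q$.

Conversely, a homomorphism to $\mathbf B$ gives polymorphisms $f_q$ with $f_{q'}(z)=f_q(z\circ\pi)$ for every arrow. The maps $G_{f_q}$ satisfy (G2) with no error. They satisfy (G1) by Lemma 8 and (G3) by Lemma 9. By Theorem 7, the Label Cover instance has value at least $\zeta$. ∎

### 4.4 Proof of Corollary 4

For a Boolean function $f$, let $m_f(p)$ be the probability that $f=1$ on independent $p$-biased bits. Then
$$\operatorname{dis}(f)=\frac23\int_0^1m_f(p)(1-m_f(p))\,dp.\tag{8}$$

Symmetric monotone functions are thresholds or constants. By Chebyshev's inequality, (8) tends to 0 as their arity grows. So symmetric polymorphisms of infinitely many arities imply sharpness.

Conversely, suppose $\operatorname{dis}(f_j)\to0$. If some $f_j$ is constant, its minors are symmetric of every arity. Otherwise choose $p_j$ with $m_{f_j}(p_j)=1/2$, and pass to a subsequence with $p_j\to p^*$. By (8) and monotonicity, $m_{f_j}(p)\to0$ for $p<p^*$ and $m_{f_j}(p)\to1$ for $p>p^*$.

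For all but at most one prime $n$, none of $1/n,\dots,(n-1)/n$ equals $p^*$. Fix such an $n$. Take the minor of $f_j$ under a uniformly random map to $[n]$. On a given input of weight $i$ it equals 1 with probability $m_{f_j}(i/n)$. By the union bound, it is symmetric with probability tending to 1 as $j\to\infty$.

So the condition in the corollary is equivalent to sharpness, and Theorem 3 applies. ∎

**Remark.** The criterion of Corollary 4 does not extend to larger domains. Let $\mathbf A=\mathbf B$ have domain $\{-1,0,1\}$ and relations $x\le y$, $x=-y$ and $(x,y)\ne(0,0)$. For rationally independent $a_i\in[1,2]$, the functions $\operatorname{sign}\sum a_ix_i$ are polymorphisms. By the law of large numbers they witness sharpness. But a symmetric polymorphism of arity at least 2 would vanish on every input with equally many $1$s and $-1$s. The supports of two such inputs can cover all coordinates, which violates the third relation.

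## 5. The promise SAT dichotomy

### 5.1 The algorithm

We have $\sigma<1$, because a point lying in all $S_j$ with $j\in F$ maps into $\bigcap_{j\in F}T_j$. We have $\rho>0$, because every $z\in P$ has a 1 in every blocking set. Suppose $\sigma\le\rho$, and put $p=(\sigma+\rho)/2\in(0,1)$.

Given a strongly satisfiable formula, consider the following LP. It has a distribution $\mu_x\in\Delta(A)$ for each variable and a distribution $\nu\in\Delta(P)$ for each clause. It requires $\nu(z_i=1)=\mu_x(S_j)$ whenever the $i$-th literal of the clause is $(x,j)$.

We first find a solution in which no $\mu_x(S_j)$ equals $p$. List the affine functions $\mu_x(S_j)-p$ as $\phi_1,\dots,\phi_n$. None vanishes at an integral solution. So by maximising and minimising $\phi_i$ we find a feasible point $y_i$ with $\phi_i(y_i)\neq0$.

Consider $y(\tau)=\sum_l\tau^{l-1}y_l\big/\sum_l\tau^{l-1}$. The numerator of each $\phi_i(y(\tau))$ is a nonzero polynomial of degree less than $n$. Hence some $\tau\in[n^2]$ gives the required solution, which has polynomial bit length.

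For this solution, the set $F_x=\{j:\mu_x(S_j)>p\}$ is not contradictory, because $p\ge\sigma$. Assign to $x$ any value of $B$ lying in $T_j$ for all $j\in F_x$.

Suppose a clause is not weakly satisfied. Since $Q$ is upward closed, the set of positions of its weakly false literals is blocking. One of these literals $(x,j)$ therefore has $\mu_x(S_j)\ge\rho\ge p$, and hence $\mu_x(S_j)>p$. But then $j\in F_x$ and the literal is weakly true, a contradiction.

### 5.2 Hardness

Suppose $\sigma>\rho$. Fix $F,\mu$ attaining $\sigma$, and fix $(P,Q),I,\nu$ attaining $\rho$, with arity $k$. Let $\Gamma$ be the ordered Boolean template with the three pairs of relations $(\le,\le)$, $(P,Q)$ and $(R,R')$, where
$$R=\{(\mathbf 1[a\in S_j])_{j\in F}:a\in A\},\qquad R'=\{0,1\}^F\setminus\{(1,\dots,1)\}.$$
Since $F$ is contradictory, $R\subseteq R'$.

*The template $\Gamma$ is NP-hard.* Let $f$ be a polymorphism. It is monotone, so $m_f$ is nondecreasing.

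Apply $f$ to independent tuples of $R$ generated by $a\sim\mu$. The output always has a 0. So $1-m_f(\mu(S_j))\ge1/|F|$ for some $j\in F$. Thus $1-m_f(p)\ge1/|F|$ for all $p\le\sigma$.

Apply $f$ to independent samples from $\nu$. The output always has a 1 in $I$. In the same way, $m_f(p)\ge1/k$ for all $p\ge\rho$.

By (8), $\operatorname{dis}(f)\ge2(\sigma-\rho)/(3k|F|)$. Theorem 3 shows that $\mathrm{PCSP}(\Gamma)$ is NP-hard.

*Reduction to $\mathrm{SAT}(\mathcal L,\mathcal C)$.* Take an instance of $\mathrm{PCSP}(\Gamma)$. Let $\preceq$ be the reflexive transitive closure of its $\le$-constraints. Introduce a variable $x_c$ for each $R$-constraint $c=(z_{c,j})_{j\in F}$, and one further variable $x_*$. Fix $j_*\in F$. Then $S_{j_*}\neq\emptyset$, because $\sigma>0$.

For a Boolean variable $z$, put
$$\operatorname{Lit}(z)=\{(x_c,j):z\preceq z_{c,j}\}\cup\{(x_*,j_*)\}.$$
For each $P$-constraint $(z_1,\dots,z_k)$, include every $(P,Q)$-clause whose tuple of literals lies in $\operatorname{Lit}(z_1)\times\dots\times\operatorname{Lit}(z_k)$. There are polynomially many.

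Suppose the Boolean instance has a strong solution. Give $x_c$ a value $a$ witnessing that the tuple of $c$ is in $R$, and give $x_*$ a value in $S_{j_*}$. Every literal in $\operatorname{Lit}(z)$ then has strong truth value at least $z$. Since $P$ is upward closed, all clauses are strongly satisfied.

Conversely, take a weakly satisfying assignment. Set $z$ to the least weak truth value of a literal in $\operatorname{Lit}(z)$.

* The order constraints hold, because $z\preceq z'$ implies $\operatorname{Lit}(z')\subseteq\operatorname{Lit}(z)$.
* Each $R'$-constraint holds, because $x_c\notin T_j$ for some $j\in F$, which makes $z_{c,j}=0$.
* Each $Q$-constraint holds, because one of its clauses uses a minimising literal in every position.

This proves Theorem 1. ∎

### 5.3 Proof of Corollary 2

A set $I$ is blocking exactly when $|I|\ge k-a+1$. Every $z\in P$ has at most $k-g$ zeros, so $\max_{i\in I}\nu(z_i=1)\ge1-(k-g)/|I|$. Equality holds when $k-g$ zeros are placed uniformly in $I$. Taking $|I|=k-a+1$ gives the stated $\rho$.

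(1) Every contradictory family contains a minimal one, of size at most $h$. The complements of its members cover $A$, so one member has measure at most $1-1/h$. Conversely, let $S_1,\dots,S_h$ be a minimal contradictory family. Choose $a_j\in\bigcap_{i\ne j}S_i$, so that $a_j\notin S_j$. The uniform distribution on these $h$ points gives every $S_j$ measure $1-1/h$.

(2) Given $\mu$, consider the list of its $b$ heaviest values. Any contradictory family contains a set $S$ disjoint from this list, and then $\mu(S)\le s/(s+b)$. Equality is attained by the family of all $s$-subsets of a fixed $(s+b)$-set, with $\mu$ uniform on that set. ∎

## 6. Hardness with any number of colours

**Proposition 10.** Fix $k,r\ge2$ and $0<\kappa<1/(2k)$. Given a set $Y$ and a set of ordered $k$-tuples of distinct elements of $Y$, it is NP-hard to distinguish the following cases.

* There is $\varphi:Y\to\mathbb T$ such that, for each tuple $(y_0,\dots,y_{k-1})$, some $\tau\in\mathbb T$ has every $\varphi(y_j)$ within $\kappa$ of $\tau+j/k$.
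* Every $r$-colouring of $Y$ has a monochromatic tuple.

*Proof.* Take $m,\varepsilon,\zeta$ from Theorem 7 with $W=r$, $L=1$ and $\delta=\kappa/2$. Let $n$ be a multiple of $k$ with $2/n\le\min(\varepsilon,\kappa/2)$. Given a Label Cover instance, let
$$Y=\{(q,x):q\text{ a question},\ x\in(\tfrac1n\mathbb Z/\mathbb Z)^{\Sigma_q}\}.$$
Join $(q,x)$ to $(q,x')$ by a link of length $\|x-x'\|$. For every arrow, join $(q',y)$ to $(q,y\circ\pi)$ by a link of length 0. Let $D$ be the shortest-path distance, which may be infinite.

Include $(y_0,\dots,y_{k-1})$ as a tuple if, for some $(q,x)\in Y$, we have $D(y_j,(q,x+j/k))\le\kappa$ for all $j$. This construction takes polynomial time.

If $\ell$ satisfies all edges, then $\varphi(q,x)=x(\ell(q))$ is 1-Lipschitz for $D$, so the first case holds. No tuple then has a repeated entry, since $\kappa<1/(2k)$. If the construction does produce a repeated entry, we may therefore output a fixed no-instance.

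Now suppose that an $r$-colouring $\chi$ has no monochromatic tuple. For each $q$ and colour $b$, the function
$$x\mapsto\min\{1,D((q,x),\chi^{-1}(b))\}$$
is 1-Lipschitz on the grid. Extend it to a 1-Lipschitz function $\mathbb T^{\Sigma_q}\to[0,1]$, and let this be component $b$ of $G_q$. Then (G1) holds.

Rounding each coordinate down to the grid moves a point by at most $1/n$. Rounding commutes with composition by $\pi$ and with shifts by $j/k$. So (G2) holds with error $2/n\le\varepsilon$.

Given $x$, let $\bar x$ be its rounding and let $b=\chi(q,\bar x)$. Then $G_q(x)_b\le1/n$. For some $j$, the point $(q,\bar x+j/k)$ is at distance more than $\kappa$ from $\chi^{-1}(b)$, since otherwise there would be a monochromatic tuple. Hence $G_q(x+j/k)_b\ge\kappa-1/n$, and (G3) holds.

By Theorem 7, the Label Cover instance has value at least $\zeta$. ∎

*Proof of Theorem 5.* Take $\kappa=1/(4kd)$, and regard the tuples as hyperedges. In the first case of Proposition 10, cut $\mathbb T$ into $d$ equal half-open arcs. Colour $y$ by the arc containing $\varphi(y)$.

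The number of vertices of an edge with a given colour lies between the numbers of points of $\tau+\frac1k\mathbb Z$ in half-open arcs of lengths $1/d-2\kappa$ and $1/d+2\kappa$. It is therefore at least
$$\Big\lfloor \frac kd-\frac1{2d}\Big\rfloor=\Big\lceil \frac kd\Big\rceil-1$$
and at most
$$\Big\lfloor \frac kd+\frac1{2d}\Big\rfloor+1=\Big\lfloor \frac kd\Big\rfloor+1.\qquad∎$$

**Remark.** Take $k=2$ and $\kappa=1/(5n)$ with $n\ge3$ odd. Then $y\mapsto\lfloor n\varphi(y)\rfloor$ sends adjacent vertices to residues differing by $\pm(n-1)/2$ modulo $n$. This is a homomorphism to an $n$-cycle. Thus $\mathrm{PCSP}(C_n,K_r)$ is NP-hard for all odd $n\ge3$ and all $r\ge3$, which is the promise graph homomorphism conjecture of [BG].

## References

* [AGH] P. Austrin, V. Guruswami, J. Håstad. $(2+\varepsilon)$-SAT is NP-hard. *SIAM J. Comput.* 46 (2017).
* [Aus] T. Austin. On the failure of concentration for the $\ell^\infty$-ball. *Israel J. Math.* 211 (2016).
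* [BBKO] L. Barto, J. Bulín, A. Krokhin, J. Opršal. Algebraic approach to promise constraint satisfaction. *J. ACM* 68 (2021).
* [BBN] D. Banakh, A. Barsukov, T.-V. Nakajima. Towards infinite PCSP: a dichotomy for monochromatic cliques. LICS 2026; arXiv:2605.09815.
* [BG] J. Brakensiek, V. Guruswami. Promise constraint satisfaction: algebraic structure and a symmetric Boolean dichotomy. *SIAM J. Comput.* 50 (2021).
* [BGS] J. Brakensiek, V. Guruswami, S. Sandeep. Conditional dichotomy of Boolean ordered promise CSPs. *TheoretiCS* 2 (2023); arXiv:2102.11854.
* [BK] D. Banakh, M. Kozik. Injective hardness condition for PCSPs. arXiv:2405.10774.
* [BKLM] M. Braverman, S. Khot, N. Lifshitz, D. Minzer. An invariance principle for the multi-slice, with applications. *Adv. Math.* 480 (2025).
* [BM] D. Banakh, K. Michno. Boolean PCSPs through the lens of Fourier analysis. arXiv:2604.22742.
* [BWZ] A. Brandts, M. Wrochna, S. Živný. The complexity of promise SAT on non-Boolean domains. *ACM Trans. Comput. Theory* 13 (2021); arXiv:1911.09065.
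* [CCHS] V. Chepoi, N. Creignou, M. Hermann, G. Salzer. The Helly property and satisfiability of Boolean formulas defined on set families. *European J. Combin.* 31 (2010).
* [CZ] L. Ciardo, S. Živný. CLAP: a new algorithm for promise CSPs. *SIAM J. Comput.* 52 (2023).
* [FK] E. Friedgut, G. Kalai. Every monotone graph property has a sharp threshold. *Proc. AMS* 124 (1996).
* [FKOS] M. Ficak, M. Kozik, M. Olšák, S. Stankiewicz. Dichotomy for symmetric Boolean PCSPs. ICALP 2019; arXiv:1904.12424.
* [FMW] Y. Fei, D. Minzer, S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378.
* [Fri] E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. *Combinatorica* 18 (1998).
* [GL] V. Guruswami, E. Lee. Strong inapproximability results on balanced rainbow-colorable hypergraphs. *Combinatorica* 38 (2018).
* [HW] W. Hurewicz, H. Wallman. *Dimension Theory*. Princeton University Press, 1941, Chapter IV.
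* [OAI] OpenAI. Hardness of finding large independent sets in three-colorable graphs. Manuscript, 2026. Cited from memory; bibliographic details not verified.
* [PCP] S. Arora, S. Safra, Probabilistic checking of proofs, *J. ACM* 45 (1998); S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy, Proof verification and the hardness of approximation problems, *J. ACM* 45 (1998); R. Raz, A parallel repetition theorem, *SIAM J. Comput.* 27 (1998).
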